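\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}
\newtheorem{q}[prop]{Question}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\dd{\sqrt{-1}\,\partial\bar\partial}
\def\Ric{{\rm Ric}}
\def\reg{{\rm reg}}
\def\N{{\cal N}}
\def\HH{{\cal H}}

\begin{document}
\title{Ancient K\"ahler-Ricci flows on Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

A solution of the Ricci flow is called ancient if it exists for all negative time. Blow-ups of singularities are ancient and noncollapsed, so the classification of such solutions is a basic problem of the subject. Compact ancient solutions were classified in real dimension two by Daskalopoulos, Hamilton and Sesum \cite{DHS}. In dimension three, Brendle, Daskalopoulos and Sesum \cite{BDS} proved that $S^3$ carries only two noncollapsed ones, the round solution and Perelman's. In these dimensions the curvature of an ancient solution is automatically nonnegative. This fails from dimension four on.

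Let $M$ be a Fano manifold of complex dimension $n\ge2$. We consider the K\"ahler-Ricci flow
\begin{equation}\label{flow}
\frac{\partial\omega}{\partial t}=\omega-\Ric(\omega),\qquad [\omega]=2\pi c_1(M).
\end{equation}
Its behavior as $t\to+\infty$ is by now well understood. Chen and Tian \cite{CT} proved exponential convergence to the Fubini-Study metric under positive bisectional curvature. The curvature assumption was removed on K\"ahler-Einstein manifolds by Perelman and Tian-Zhu \cite{SeT,TZhu}. On a general Fano manifold the flow tends to a K\"ahler-Ricci soliton on a possibly singular variety \cite{TZ,Ba18,CW}, obtained from $M$ by a two-step degeneration \cite{CSW}. For recent progress on finite time singularities in other K\"ahler classes, see \cite{JS,CCHZ}.

Much less is known as $t\to-\infty$. Noncollapsed ancient solutions with nonnegative bisectional curvature were classified by Y. Li \cite{Li}. Deruelle and Ozuch \cite{DO} constructed four-dimensional ancient Ricci flows coming out of certain orbifolds by gluing. We know of no classification without a curvature assumption, even on $\CC P^2$. In this paper we classify the noncollapsed ancient solutions of (\ref{flow}) on every Fano manifold. Here {\it noncollapsed} means that Perelman's $\nu$-entropy is bounded from below independently of $t$.

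\begin{defi}\label{datum}
A soliton degeneration of $M$ consists of
\begin{enumerate}
\item the image $X\subset\PP^N$ of $M$ under a basis of $H^0(M,-kK_M)$;
\item a diagonalizable matrix $\xi$ with real eigenvalues, such that the flat limit $Y=\lim_{t\to-\infty}e^{t\xi}X$ is a projectively normal $\mathbb Q$-Fano variety, embedded by $|-kK_Y|$;
\item a gradient K\"ahler-Ricci soliton $\omega_Y$ on $Y$, smooth on $Y_\reg$ and with bounded potential, such that $\omega_Y-\Ric(\omega_Y)=L_\xi\omega_Y$.
\end{enumerate}
Two such data are equivalent if, after passing to a common multiple of $k$, the two embeddings differ by a matrix $p$ for which $e^{t\xi'}pe^{-t\xi}$ converges in $PGL(N+1)$, as $t\to-\infty$, to an isometry $(Y,\omega_Y)\to(Y',\omega_{Y'})$.
\end{defi}

The first two items form a special $\mathbb R$-test configuration of $M$. The third requires its generator to be the soliton vector field, with the sign opposite to the one occurring in \cite{CSW}.

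Put $\omega_0=\frac1k\dd\log|z|^2$. Given an ancient solution, write the image of $\omega(t)$ on $e^{t\xi}X$ as $\omega_0+\dd\psi_t$, and write $\omega_Y=\omega_0+\dd\psi_Y$. We say that the solution {\it emanates from} $(X,\xi,\omega_Y)$ if, for suitable additive constants, $\psi_t(x_t)\to\psi_Y(y)$ whenever $t\to-\infty$ and $x_t\to y$.

\begin{theo}\label{main}
Let $M$ be a Fano manifold. Every noncollapsed ancient solution of (\ref{flow}) emanates from a soliton degeneration of $M$, which is unique up to equivalence, and the convergence is exponentially fast. Conversely, exactly one noncollapsed ancient solution emanates from each soliton degeneration of $M$.
\end{theo}

The existence of $\omega_Y$ is an algebraic stability condition on $(Y,\xi)$, and $\omega_Y$ is unique up to automorphisms \cite{BW,HL}. So the theorem turns the classification into a problem of algebraic geometry. We solve this problem for the projective plane.

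\begin{cor}\label{plane}
Up to automorphisms and translations in time, there are exactly two noncollapsed ancient solutions of (\ref{flow}) on $\CC P^2$. One is the Fubini-Study metric. The other is $SO(3)$-invariant and emanates from the orbifold soliton on $\PP(1,1,4)$.
\end{cor}

\begin{rem}
In particular the limit at $t=-\infty$ is unique, and a single degeneration leads to it. If this limit is K\"ahler-Einstein, then $\xi=0$ and the solution is static.
\end{rem}

\begin{rem}
The noncollapsing assumption is needed, as products with the King-Rosenau solution show. When $b_2(M)=1$, every ancient K\"ahler-Ricci flow on $M$ rescales to a solution of (\ref{flow}).
\end{rem}

The usual way to classify ancient solutions is to linearize at the limit and to match the result with models for the regions of high curvature. Here the limit may have arbitrary log terminal singularities, and no such models are available. We avoid them by means of a comparison estimate for two flows living on {\it different} projective varieties. It says that the difference of their potentials behaves like a solution of the heat equation, up to an error which is a power of the distance between the varieties in the Hilbert scheme. Along a soliton degeneration this error decays exponentially, and an iteration gives existence and uniqueness. For a given ancient solution, the same estimate shows that the metrics are exponentially close to being torus invariant. Monotonicity of the entropy then excludes the second step of the degeneration.

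Several ideas come from earlier work. The construction of the first degeneration follows Donaldson-Sun \cite{DS} and Chen-Sun-Wang \cite{CSW}. The absence of a second step is a parabolic analogue of a theorem of Sun and Zhang \cite{SuZ} on complete Calabi-Yau manifolds, and the entropy inequality behind it goes back to He \cite{He}. The use of Skoda's division theorem for H\"older estimates is due to Guo, Ko{\l}odziej, Song and Sturm \cite{GKSS}.

Section 2 collects the basic estimates. Section 3 shows that the geometry degenerates at most polynomially near the singular set, and Section 4 contains the comparison estimate. In Section 5 we study flows near a soliton. The two directions of Theorem \ref{main} occupy Sections 6 and 7. Section 8 treats $\CC P^2$. In Section 9 we finish the proofs and raise two questions.

\section{Basic K\"ahler geometry}

\subsection{Notations and the flow}

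Let $V=\int_M\omega^n$, $\Delta={\rm tr}_\omega\dd$ and $R={\rm tr}_\omega\Ric$. The Ricci potential $u$ is defined by
\[
\omega-\Ric(\omega)=\dd u,\qquad \int_Me^{-u}\omega^n=V.
\]
The measure $\mu=e^{-u}\omega^n$ is a Hermitian metric $e^{-\varphi}$ on $-K_M$ with curvature $\omega$. We use it to define $|s|$ and $\|s\|^2=\int|s|^2d\mu$ for sections of powers of $-K_M$. Put $H=-\frac1V\int u\,d\mu\ge0$. Along the flow,
\begin{equation}\label{evol}
\dot\varphi=u+H,\qquad \dot u=\Delta u+u+H,\qquad \Delta u=n-R,
\end{equation}
\begin{equation}\label{mono}
\dot H=-\frac1V\int_M\left(|\nabla u|^2-(u+H)^2\right)d\mu\le0.
\end{equation}
The sign in (\ref{mono}) is Futaki's weighted Poincar\'e inequality \cite{Fu}.

We say that a metric satisfies $(E_A)$ if $R\ge0$ and Perelman's $\mathcal W$-functional is at least $-A$ at all scales $0<\tau\le1$. By Perelman's monotonicity \cite{Pe}, this condition is preserved by (\ref{flow}), and an ancient solution is noncollapsed exactly when it satisfies $(E_A)$ for some $A$ at all times. The condition implies the Sobolev inequality \cite{Zh}
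\begin{equation}\label{sob}
\|f\|^2_{L^{2n/(n-1)}}\le C\int_M\left(|\nabla f|^2+(R+1)f^2\right)\omega^n.
\end{equation}
Let $\nu_x$ be the conjugate heat kernel measure at time $t-\tau$, based at $(x,t)$, where $\tau\le1$. By \cite{Zh,HN,Ba20},
\begin{equation}\label{heat}
\nu_x\le C\tau^{-n}\omega(t-\tau)^n,\qquad {\rm Var}_{\nu_x}(f)\le C\tau\int_M|\nabla f|^2d\nu_x.
\end{equation}

\subsection{Perelman's estimates without an initial metric}

The constants in Perelman's estimates \cite{SeT} depend on the initial metric. We first remove this dependence.

\begin{lem}\label{per}
If $(E_A)$ holds on $[t-3,t]$, then $|u|$, $|\nabla u|$, $R$ and the diameter at time $t$ are bounded by $C(M,A)$.
\end{lem}

\begin{proof}
For $f=e^{-pu/2}$ and $p\ge1$, integration by parts gives
\[
\int\left(\tfrac4p|\nabla f|^2+Rf^2\right)\omega^n=n\int f^2\omega^n.
\]
Moser iteration with (\ref{sob}), started at $p=1$, gives $u\ge-C$. Hence $H\le C$. Choose $C$ so that $v=u+C\ge1$. Then
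\[
\int|\nabla v^{1/3}|^2\omega^n=\frac13\int v^{-1/3}\Delta v\,\omega^n\le nV.
\]
Fix a time $s$, and put $h=v(s-\tau)^{1/3}$ and $m(x)=\int h\,d\nu_x$. By (\ref{evol}),
\begin{equation}\label{rep}
\Big|v(x,s)-e^\tau\int h^3d\nu_x\Big|\le C.
\end{equation}
Since $\min u\le0$, we get $\min m\le C$. By (\ref{heat}) and Chebyshev's inequality, the set $\{|h-m(x)|\le C\tau^{-n/2}\}$ has volume at least $c\tau^n$ for every $x$. The range of $m$ is an interval and the total volume is $V$, so $\max m\le C\tau^{-3n/2}$. Thus $\int h^2d\nu_x\le C\tau^{-3n}$, and (\ref{rep}) gives
\[
\max v(s)\le C\tau^{-3n}\left(\max v(s-\tau)\right)^{1/3}.
\]
Iterating with $\tau=\frac12,\frac14,\dots$ bounds $u$ on $[t-2,t]$. The smoothing lemma \cite[Lemma 1]{PSSW} then bounds $|\nabla u|$ and $\Delta u$ at time $t$. Finally, (\ref{sob}) bounds the volume of unit balls from below, and hence the diameter from above.
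\end{proof}

\subsection{Projective embeddings}

Call $\omega$ {\it $A$-regular} if it is the time $0$ slice of a solution satisfying $(E_A)$ on $[-10,\infty)$. For such a metric, Moser iteration gives
\begin{equation}\label{mean}
|s|^2(x)\le Cl^n\int_{B(x,l^{-1/2})}|s|^2d\mu,\qquad s\in H^0(-lK_M),
\end{equation}
and also $|\nabla s|\le C_l\|s\|$ (see \cite{TZ}). By Lemma \ref{per}, the flow and its parabolic rescalings, polarized by $-lK_M$, lie in one of the classes studied by Chen and Wang. Their partial $C^0$ estimate, and its consequences as in \cite{DS,CSW}, read as follows.

\begin{theo}\cite{CW}\label{cw}
There is $k_0=k_0(M,A)$ such that, for every $A$-regular metric and every multiple $l$ of $k_0$, an orthonormal basis of $H^0(-lK_M)$ satisfies $\sum|s_i|^2\ge cl^n$. If $k$ is sufficiently divisible, then every limit in the Hilbert scheme of the images of $M$ under such bases of $H^0(-kK_M)$ is a projectively normal $\mathbb Q$-Fano variety $Y$, embedded by $|-kK_Y|$.
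\end{theo}

Fix $A$ and such a $k\ge(n+2)k_0$. A {\it state} $S=(X,\omega)$ consists of an $A$-regular metric and the image $X\subset\PP^N$ of $M$ under a basis of $H^0(-kK_M)$. Its {\it distortion} is the ratio of the extreme eigenvalues of the Gram matrix of this basis. We write $S(t)=(X,\omega(t))$ for the evolved state, and $gS$ for the image of $S$ under $g\in GL(N+1)$.

From now on, constants depend on $M$, $A$, $k$ and a bound for the distortion. The positive exponents $c,\alpha,\beta,\gamma$ may be decreased finitely many times. Writing $\omega=\omega_0+\dd\psi$, the estimates above give
\begin{equation}\label{basic}
{\rm osc}\,\psi+|\nabla\psi|_\omega\le C,\qquad\omega_0\le C\omega.
\end{equation}

\section{Estimates near the singular set}

\subsection{A H\"older estimate}

Let $|x-y|$ be the chordal distance in $\PP^N$.

\begin{prop}\label{holder}
Every state satisfies $c|x-y|\le d_\omega(x,y)\le C|x-y|^\alpha$.
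\end{prop}

\begin{proof}
The first inequality follows from (\ref{basic}). For the second, fix $x,y$ and put
\[
\delta_l=\sup\{l^{-n/2}|s(y)|:\ s\in H^0(-lk_0K_M),\ \|s\|\le1,\ s(x)=0\}.
\]
Let $l\ge n+2$ and $j=\lfloor l/(n+2)\rfloor$. Choose an orthonormal basis $s_i$ of $H^0(-jk_0K_M)$ with $s_i(x)=0$ for $i>1$. Then $\sum|s_i|^2$ is comparable to $j^n$. Skoda's division theorem \cite{Sk}, with the weight $(\sum|s_i|^2)^{-n-2}$, writes any $s$ as above in the form
\[
s=\sum s_if_i,\qquad f_i\in H^0(-(l-j)k_0K_M),\qquad\sum\|f_i\|^2\le Cj^{-n}.
\]
Necessarily $f_1(x)=0$. Estimating $s_1f_1$ and the other terms separately at $y$, we get $\delta_l\le C(\delta_{l-j}+\delta_j)$. Both $j$ and $l-j$ are at most $(1-\frac1{2n+4})l$, so $\delta_l\le l^C\max_{j\le n+1}\delta_j$. Multiplication by a section peaked at $y$ bounds this maximum by $C\delta_{k/k_0}$. Hence
\begin{equation}\label{dl}
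\delta_l\le Cl^C|x-y|.
\end{equation}

Suppose now that $d_\omega(x,y)\ge Dl^{-1/2}$ with $D$ large. Take $s\in H^0(-lk_0K_M)$ of unit norm with $|s(y)|\ge cl^{n/2}$. Take a cutoff $\chi$ equal to $1$ on $B(y,l^{-1/2})$ and to $0$ on $B(x,l^{-1/2})$, with $|\nabla\chi|\le2\sqrt l/D$. H\"ormander's estimate for the measure $\mu$ requires no Ricci bound. It gives a holomorphic section within $L^2$ distance $C/D$ of $\chi s$. By (\ref{mean}), this section has size at least $cl^{n/2}$ at $y$ and at most $Cl^{n/2}/D$ at $x$. Subtracting a small multiple of a section peaked at $x$, we get $\delta_l\ge c$. Apply (\ref{dl}) with the least admissible $l$.
\end{proof}

Thus $\psi$ is uniformly H\"older continuous. We extend it to $\PP^N$ with the same H\"older bound and keep the same letter.

\subsection{Nearby varieties}

The varieties underlying states of bounded distortion have compact closure in the Hilbert scheme. Let $\HH$ be a small compact neighborhood of this closure inside the closure of the $GL(N+1)$-orbit of $M$. Its members are normal. Fix a large degree, and let $d(X,X')$ be the Grassmannian distance between the ideals of $X$ and $X'$ in that degree.

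We need a volume form which depends in a controlled way on $X\in\HH$. For $I=(i_0,\dots,i_n)$ let
\[
J_I=\sum_a(-1)^az_{i_a}\,dz_{i_0}\wedge\dots\widehat{dz_{i_a}}\dots\wedge dz_{i_n}.
\]
Consider tuples $(P_I)$ of polynomials of degree $k(n+1)-1$, orthogonal to the ideal of $X$, which are proportional to $(J_I^k)$ at each point of $X_\reg$. This is a linear condition. If $X$ is as in Theorem \ref{cw}, its solutions form a line, because $\mathcal O(1)=-kK_X$ and holomorphic functions on $X_\reg$ are constant. Finitely many smooth points suffice to cut out this line. For nearby members of $\HH$ the solution space has dimension at most one by semicontinuity, and at least one because they are limits of copies of $M$. So it is a line which depends in a Lipschitz way on $X\in\HH$.

Let $P$ be a unit vector in this line. Let $Q$ be the tuple of $(N-n)$-minors of the Jacobian of an orthonormal basis of the ideal. Using pointwise Fubini-Study norms, put
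\[
\Omega_X=|P|^{-2/k}\omega_0^n,\qquad\sigma=\sigma_X=c\,|P|\,|Q|\le1.
\]
Then $\Ric(\Omega_X)=\omega_0$, the function $\sigma$ is Lipschitz in $(X,x)$, and $\dd\log\sigma\ge-C\omega_0$. The implicit function theorem gives the following.
\begin{itemize}
\item[$(G)$] If $\sigma_X(x)\ge\eta$ and $d=d(X,X')\le c\eta^C$, then in the ball of radius $c\eta^C$ about $x$ both $X$ and $X'$ are holomorphic graphs over $T_xX$. The two graphs, and the logarithms of the densities of $\Omega_X$ and $\Omega_{X'}$, are bounded by $C_j\eta^{-C_j}$ in $C^j$ and differ by at most $C_jd\,\eta^{-C_j}$ in $C^j$.
\end{itemize}

For a state, $\mu$ is a constant multiple of $e^{-\psi}\Omega_X$. By (\ref{basic}) and the fixed total volume, $\omega^n$ is comparable to $\Omega_X$. Hence $c\,\omega_0\le\omega\le C\sigma^{-C}\omega_0$. The interior estimates of Sherman and Weinkove \cite{SW} depend polynomially on such a bound, so
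\begin{equation}\label{poly}
|\nabla^j\psi|_{\omega_0}\le C_j\sigma^{-C_j},\qquad j\ge1.
\end{equation}

\begin{lem}\label{vol}
For $X\in\HH$ we have $\int_{\{\sigma\le\eta\}}\omega_0^n\le C\eta^c$. Each ball of radius $r$ centered on $X$ contains a point of $X$ with $\sigma\ge cr^C$. For a state we have in addition
\[
\int_{\{\sigma\le\eta\}}\omega^n\le C\eta^c,\qquad\int_{\{\eta\le\sigma\le e\eta\}}|\nabla\log\sigma|^2\omega^n\le C.
\]
\end{lem}

\begin{proof}
The first estimate is local in $(X,x)$. Locally $\omega_0^n$ is dominated by a sum of pull-backs of Lebesgue measure under finite linear projections to $\CC^n$. Take a component of $P\otimes Q$ which is not identically zero, and multiply its values over the fibres of such a projection. This gives a nonzero holomorphic function which varies continuously with $X$. The Weierstrass preparation theorem bounds the measure of its sublevel sets uniformly. The second assertion follows, since the ball has $\omega_0$-volume at least $cr^{2n}$.

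For the third we argue as in \cite{DNS}. Let $m_j(\eta)$ be the mass of $\omega^j\wedge\omega_0^{n-j}$ on $\{\sigma\le\eta\}$, and put
\[
\chi=\max(\log\sigma,1+\log\eta)-\max(\log\sigma,\log\eta).
\]
Let $\psi_r$ be a mollification of $\psi$ at scale $r$ in $\PP^N$. In $\int\chi\,\omega^j\wedge\omega_0^{n-j}$, write one factor $\omega$ as $(\omega_0+\dd\psi_r)+\dd(\psi-\psi_r)$ and integrate the second term by parts. As $\chi$ is a difference of $C\omega_0$-plurisubharmonic functions,
\[
m_j(\eta)\le Cr^{-2}m_{j-1}(e\eta)+Cr^\alpha.
\]
Induction on $j$ gives the claim. The last integral equals $\int\chi\,\Delta\log\sigma\,\omega^n$, and $\Delta\log\sigma\ge-C$ has bounded $L^1$ norm.
\end{proof}

By $(G)$ and this lemma, the Hausdorff distance between $X$ and $X'$ is at most $Cd(X,X')^c$.

Every sequence of states of bounded distortion has a subsequence along which the varieties converge to some $Y$, and the potentials converge uniformly on $\PP^N$ and smoothly on $Y_\reg$. The same holds for their flows. We call the result a {\it limit state}. By Lemma \ref{vol}, integrals of bounded quantities converge, in particular $H$ and the Gram matrix. The limit flow is the unique bounded solution on $Y$ with its initial value \cite{BG}. All the estimates above pass to limit states.

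\section{Comparison of two flows}

For two states or limit states put
\[
w=\psi'-\psi,\qquad\|S-S'\|={\rm osc}_{X\cup X'}\,w,\qquad d=d(X,X').
\]
By H\"older continuity, $\|S-S'\|$ is independent of the extensions and invariant under bounded subsets of $GL(N+1)$, up to errors $O(d^\alpha)$. The triangle inequality holds with errors of the same kind. We evolve potentials by
\begin{equation}\label{ma}
\dot\psi=\log\frac{(\omega_0+\dd\psi)^n}{\Omega_X}+\psi,
\end{equation}
with any choice of the additive constant at time $0$.

\begin{theo}\label{comp}
There is $\beta\in(0,\alpha]$ such that, for small $d$,
\begin{equation}\label{c1}
\sup_{X\cup X'}|w(t)|\le C\Big(\sup_{X\cup X'}|w(0)|+d^\beta\Big),\qquad0\le t\le1,
\end{equation}
\begin{equation}\label{c2}
\sup_{X\cup X'}|w(1)|\le C\Big(\int_X|w(0)|\,\omega^n+\int_{X'}|w(0)|\,\omega'^n+d^\beta\Big).
\end{equation}
\end{theo}

\begin{proof}
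It suffices to treat states. Let $h$ solve $\dot h=\Delta h+h$ along the flow on $X$, with $h(0)=w(0)$. We will show that
\begin{equation}\label{goal}
w\le h+Cd^\beta\quad\mbox{on }X\times[0,1].
\end{equation}
Together with the symmetric statement on $X'$ and (\ref{heat}), this proves the theorem.

The heat equation coupled to the flow preserves sup bounds and Lipschitz bounds up to a constant factor, and hence H\"older bounds. By Proposition \ref{holder}, we may assume that $\psi$, $\psi'$ and $h$ are uniformly $C^\alpha$ for the chordal distance. Let $\rho=Cd^c$ bound both $d$ and the Hausdorff distance. (If $d=0$, let $\rho$ tend to $0$.) Put $\epsilon=\rho^b$, where $0<b<\alpha/2$ will be small. On $X\times X'\times[0,1]$ consider
\[
F=e^{-t}\big(\psi'(y,t)-\psi(x,t)-h(x,t)\big)+\epsilon\log\sigma(x)-\frac{|x-y|^2}{\rho}-\Lambda\epsilon t,
\]
and let $(x,y,t)$ be a maximum point.

Comparing $y$ with the point of $X'$ nearest to $x$, we get $|x-y|\le C\rho^{1/2}$, and then
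\begin{equation}\label{pen}
|x-y|^2\le C\rho^{1+\alpha/2}.
\end{equation}
By Lemma \ref{vol}, there is $x_1\in X$ within distance $\epsilon^{1/\alpha}$ of $x$ with $\sigma(x_1)\ge c\epsilon^C$. Comparing with $x_1$ and its nearest point on $X'$ gives $\epsilon\log\sigma(x)\ge\epsilon\log\sigma(x_1)-C\epsilon$. So $\sigma(x)\ge c\epsilon^C$, with constants independent of $b$.

For small $b$ we may therefore use $(G)$. Parametrize the two graphs by maps $x(\zeta)$ and $y(\zeta)$, translating each base coordinate so that $x(0)=x$ and $y(0)=y$. The holomorphic map $x(\zeta)-y(\zeta)$ has $C^2$ norm at most $C\epsilon^{-C}(|x-y|+\rho)$. By (\ref{pen}), the Hessian of $|x(\zeta)-y(\zeta)|^2/\rho$ is $O(\epsilon^{-C}\rho^{\alpha/2})$. So are the differences between the two pull-backs of $\omega_0$, and between the logarithms of the two volume forms $\Omega_X,\Omega_{X'}$. Fix $b$ so small that all these errors are $O(\epsilon)$.

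Suppose $t>0$, and regard $F$ as a function of $(\zeta,t)$. We use (\ref{ma}), the inequality $\log(\omega'^n/\omega^n)\le{\rm tr}_\omega\omega'-n$, and $\omega_0\le C\omega$. They give
\[
0\le\partial_tF-\Delta F\le C\epsilon-\Lambda\epsilon,
\]
which is false for large $\Lambda$. Hence $t=0$ and $F\le C\epsilon$ everywhere. Every point of $X$ is within $\epsilon^{1/\alpha}$ of a point where $\sigma\ge c\epsilon^C$. Therefore $w-h\le C\epsilon|\log\epsilon|$, which proves (\ref{goal}).
\end{proof}

\section{Flows near a soliton}

\subsection{The first eigenspace}

Let $Y$ be a limit state. By Lemma \ref{vol}, there are cutoffs on $Y_\reg$ which increase to $1$ and whose Dirichlet energy tends to $0$. Let $H^1$ be the closure of $C_c^\infty(Y_\reg)$; it contains all bounded smooth functions of finite energy. The Sobolev inequality passes to the limit, so $H^1$ embeds compactly in $L^2$. Hence the form $\int|\nabla f|^2d\mu$ on real functions has discrete spectrum in $L^2(\mu)$. Let $\N$ be its eigenspace for the eigenvalue $1$.

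\begin{lem}\label{spec}
All nonzero eigenvalues are at least $1$. If $f\in\N$, then $\nabla^{1,0}f$ is holomorphic on $Y_\reg$.
\end{lem}

\begin{proof}
Approximate $f\in H^1$ by functions of compact support, move them to states $X_i\to Y$, and subtract their means. The first assertion follows from the weighted Poincar\'e inequality on $X_i$. If $f\in\N$, the resulting functions satisfy $\int(|\bar\partial f_i|^2-f_i^2)d\mu\le\epsilon_i^2\to0$. On $X_i$, an eigenfunction $v$ of the weighted $\bar\partial$-Laplacian with eigenvalue $\lambda$ satisfies \cite{Fu}
\[
\int|\bar\nabla\bar\nabla v|^2d\mu=(\lambda-1)\int|\bar\partial v|^2d\mu,
\]
and different eigenspaces are orthogonal for the left side. Let $f_i'$ be the projection of $f_i$ to the eigenvalues in $[1,1+\epsilon_i]$. Then $\|f_i-f_i'\|^2\le\epsilon_i$ and $\|\bar\nabla\bar\nabla f_i'\|^2\le C\epsilon_i$. So $\bar\nabla\bar\nabla f=0$.
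\end{proof}

For $f\in\N$, let $\zeta_f$ be the gradient of $f$, normalized by $L_{\zeta_f}\omega=\dd f$. Since $Y$ is normal, it acts canonically on $H^0(Y,-kK_Y)$, and we regard it as a matrix. The field $J\zeta_f$ preserves $\omega$, hence $\mu$ and $u$. So $\zeta_f$ is Hermitian for the $L^2$ inner product. The function $(e^{s\zeta_f})^*\varphi-\varphi$ is convex in $s$, is bounded for $|s|\le2$, and has derivative $f$ at $s=0$. Therefore $f$ is bounded, and
\begin{equation}\label{orbit}
\|e^{\zeta_f}Y-Y\|\le C\|f\|_{L^2}\quad\mbox{if }\|f\|_{L^2}\le1.
\end{equation}

We call $Y$ a {\it soliton state} if $u+H\in\N$, and we then put $\xi=\zeta_{u+H}$. In this case $e^{t\xi}Y(t)=Y$, and every $\zeta_f$ commutes with $\xi$. For any state or limit state $S$ we write
\[
S^t=e^{t\xi}S(t).
\]

\subsection{Linearization}

Fix a soliton state $Y$, and let $1+\lambda$ be its least eigenvalue greater than $1$. Constants may now depend on $Y$.

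\begin{lem}\label{lin}
Let $S_i,S_i'$ be states or limit states converging to $Y$. Suppose that $\|S_i-S_i'\|\le b_i$, where $b_i>0$ and $d(X_i,X_i')^\beta=o(b_i)$. Along a subsequence, the difference of the potentials of $S_i'^{\,t}$ and $S_i^t$, divided by $b_i$, converges modulo constants to a function $w$ on $Y_\reg\times(0,\infty)$. The projection $f$ of $w(t)$ to $\N$ is independent of $t$. Moreover $\|f\|_{L^2}\le C_0$, and for each $m\ge2$,
\[
\limsup_{i\to\infty}\ b_i^{-1}\|S_i^m-S_i'^{\,m}\|\le C_0\big(\|f\|_{L^2}+e^{-\lambda m}\big).
\]
The constant $C_0$ does not depend on $m$ or on the sequences.
\end{lem}

\begin{proof}
Choose the constants so that $|w_i(0)|\le b_i$. By (\ref{c1}), $w_i/b_i$ is bounded on bounded time intervals. Subtract the two equations (\ref{ma}) in the coordinates given by $(G)$. We obtain a linear parabolic equation for the difference, with smoothly converging coefficients and a source of size $O(d)=o(b_i)$. So a subsequence converges on $Y_\reg$. In the moving frame, the limit solves
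\[
\dot w=(\Delta-\xi)w+w.
\]
The operator $\Delta-\xi$ generates the form $\int|\nabla f|^2d\mu$. Since $w$ is bounded, the cutoffs show that it has finite energy and is given by the semigroup. Hence $w(t)=f+O(e^{-\lambda t})$ in $L^2$, modulo constants.

Now apply (\ref{c2}) to $S_i^{m-1}$ and $S_i'^{\,m-1}$. These converge to $Y$, so the constant in (\ref{c2}) is independent of $m$. By Lemma \ref{vol}, the integrals in (\ref{c2}), divided by $b_i$, converge to those of $w(m-1)$.
\end{proof}

\begin{prop}\label{step}
There are $m$, $\epsilon$ and $C$ with the following property. If a state $S$ has $b=\|S-Y\|\le\epsilon$ and $d=d(X,Y)\le\epsilon$, then there is $f\in\N$ with $\|f\|_{L^2}\le C_0b$ and
\[
\|e^{\zeta_f}S^m-Y\|\le\tfrac12b+Cd^\beta.
\]
\end{prop}

\begin{proof}
Fix a large $m$, and suppose that the statement fails for $S_i$ with $\epsilon=1/i$ and $C=i$. Taking $f=0$ and using (\ref{c1}), we see that $d_i^\beta=o(b_i)$. Lemma \ref{lin} for the pairs $(Y,S_i)$ gives $w$ and $f$. By (\ref{orbit}) the lemma also applies to the pairs $(e^{-b_i\zeta_f}Y,S_i)$, with $Cb_i$ in place of $b_i$. The limit is now a multiple of $w-f$, whose projection to $\N$ vanishes. Hence
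\[
\limsup b_i^{-1}\|e^{b_i\zeta_f}S_i^m-Y\|\le Ce^{-\lambda m},
\]
with $C$ independent of $m$. This is a contradiction.
\end{proof}

\begin{theo}\label{track}
Suppose that $e^{t\xi}X\to Y$ as $t\to-\infty$. There are $\epsilon,\gamma,C>0$ and $t_0$ with the following property. Let $\omega(t)$, $t\ge t_1$, be a flow of $A$-regular metrics on $X$, and put $b(t)=\|e^{t\xi}(X,\omega(t))-Y\|$. If $b(t_1)\le\epsilon$, then
\[
b(t)\le C\big(b(t_1)+e^{\gamma t}\big),\qquad t_1\le t\le t_0.
\]
\end{theo}

\begin{proof}
Decomposing the Hilbert point of $X$ into weight vectors, we get $d(e^{t\xi}X,Y)^\beta\le Ce^{\gamma t}$. Put $s_j=t_1+jm$, $g_0=1$ and $b_j=\|g_jS^{s_j}-Y\|$. Define $g_{j+1}=e^{\zeta_{f_j}}g_j$ by applying Proposition \ref{step} to $g_jS^{s_j}$. The $g_j$ preserve the variety $Y$ and commute with $\xi$. As long as $\sum\|f_i\|_{L^2}\le1$ and $b_j$ is small,
\[
b_{j+1}\le\tfrac12b_j+Ce^{\gamma s_j},\qquad\mbox{so}\qquad\sum_{i\le j+1}b_i\le C(b_0+e^{\gamma s_j}).
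\]
Thus the construction continues up to time $t_0$, if $\epsilon$ and $e^{t_0}$ are small. The distortion stays bounded, because the Gram matrices stay close to that of $Y$. We conclude by (\ref{orbit}), using (\ref{c1}) between the times $s_j$.
\end{proof}

\section{Existence and uniqueness}

Fix a soliton degeneration $(X,\xi,\omega_Y)$. Let $G$ be the identity component of the group of automorphisms of $Y$ which commute with $\xi$. By \cite{BW}, the isometries in $G$ form a maximal compact subgroup $K$, and $G$ acts transitively on the solitons with vector field $\xi$. We choose coordinates in which $K$ is unitary.

We may replace $k$ by a multiple $lk$, using the polynomials of degree $l$ orthogonal to the ideal of $Y$. This changes neither $\omega_0|_Y$ nor the meaning of ``emanates from''. We also recall from \cite{LWX} that the total mass of the volume forms $\Omega$ is continuous in a $\mathbb Q$-Gorenstein family of $\mathbb Q$-Fano varieties. So
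\begin{equation}\label{mass}
\int_{X'}\Omega_{X'}\to\int_Y\Omega_Y<\infty
\end{equation}
when copies $X'$ of $M$ tend to $Y$.

\subsection{Initial metrics}

For a copy $X'$ of $M$ near $Y$, Yau's theorem gives a metric $\omega'=\omega_0+\dd\psi'$ whose volume form is a multiple of $\Omega_{X'}$. Then $\Ric(\omega')=\omega_0>0$, and we may take $\psi'$ to be the Ricci potential.

\begin{lem}\label{init}
For $X'$ close to $Y$, the metrics $\omega'$ satisfy $(E_A)$, where $A$ depends only on $(Y,\omega_0|_Y)$. As $X'\to Y$, their flows converge to a $K$-invariant flow $Y_0(t)$ on $Y$.
\end{lem}

\begin{proof}
The diameter is bounded as in \cite{To}. On a fixed coordinate ball in the regular part, ${\rm tr}_{\omega_0}\omega'$ has bounded integral. Averaging over segments, we find an $\omega'$-ball of bounded radius which contains half of the coordinate ball. By (\ref{mass}), its volume is at least $c$. Since $\Ric\ge0$ and the total volume is $V$, Yau's linear volume growth estimate bounds the diameter. This bounds the Sobolev constant and gives $(E_A)$. From now on let $k$ be sufficiently divisible for this $A$.

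As in Lemma \ref{per}, $\psi'\ge-C$ and $\min\psi'\le0$. Since $\Delta\psi'\le n$, Green's formula gives $\int|\psi'|\,\Omega_{X'}\le C$. So the $\omega_0$-plurisubharmonic functions $\psi'$ are bounded above on compact subsets of $Y_\reg$. Near a singular point, add a local potential of $\omega_0$ and take the maximum over the fibres of a finite projection to $\CC^n$. The result is plurisubharmonic, and is bounded above on circles avoiding the branch locus of $Y$. Hence $\psi'$ is uniformly bounded.

The Chern-Lu inequality now gives $\omega_0\le C\omega'$. So the $\psi'$ converge smoothly on $Y_\reg$ to the bounded solution of the limiting Monge-Amp\`ere equation, which is unique \cite{EGZ}. By (\ref{evol}) the evolved potentials are uniformly Lipschitz in $t$. They converge to the unique bounded flow with this initial value \cite{BG}. Both uniqueness statements together imply $K$-invariance.
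\end{proof}

\begin{lem}\label{approach}
There are $s_j\to\infty$ and $g_j\in G$ such that the limit states $g_jY_0(s_j)$ converge to $(Y,\omega_Y)$. In particular, $(Y,\omega_Y)$ is a soliton state.
\end{lem}

\begin{proof}
Let $\theta=L_\xi\varphi$ be the Hamiltonian of $\xi$ for $Y_0(t)$. Then $\int\theta\,d\mu=0$. The numbers $Z=\int e^{-\theta}\omega^n$ and $\int\theta e^{-\theta}\omega^n$ do not depend on the invariant metric \cite{BW}, and the second vanishes for the soliton. Hence the modified Ding functional $D$ of \cite{BW} satisfies
\[
\frac{dD}{dt}=\int_Y(u-\theta)\Big(\frac{e^{-u}}V-\frac{e^{-\theta}}Z\Big)\omega^n\le0.
\]
By Han and Li \cite{HL}, the existence of a soliton implies that $D$ is $G$-invariant and $D(\varphi)\ge c\inf_{g\in G}J(g^*\varphi)-C$ on $K$-invariant metrics, where $J$ is Aubin's energy. So there are $s_j\to\infty$ and $g_j\in G$ such that $\frac{dD}{dt}(s_j)\to0$ and $g_jY_0(s_j)$ has bounded energy.

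A set of normalized potentials of bounded energy is relatively compact in $L^1$, and $\psi\mapsto e^{-\psi}$ is continuous on its closure with values in every $L^p(\Omega_Y)$ \cite{BBEGZ}. Hence the distortion is bounded, and a subsequence converges to a limit state on $Y$. For this limit $u-\theta$ is constant, so it is a soliton with vector field $\xi$. An element of $G$ carries it to $\omega_Y$.
\end{proof}

\subsection{The ancient solution}

\begin{theo}\label{exist}
Exactly one noncollapsed ancient solution emanates from $(X,\xi,\omega_Y)$.
\end{theo}

\begin{proof}
Let $s_j,g_j$ be as in Lemma \ref{approach}. For fixed $j$, the varieties $g_j^{-1}e^{t\xi}X$ tend to $Y$ as $t\to-\infty$. Take $t=t_j$ very negative, run the flow from the metric $\omega'$ on this variety for time $s_j$, and apply $g_j$. By Lemmas \ref{init} and \ref{approach}, we obtain states on $e^{t_j\xi}X$ which converge to $(Y,\omega_Y)$, with $t_j\to-\infty$.

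Regard them as metrics on $X$ at time $t_j$, and continue the flows. By Theorem \ref{track} they satisfy $b(t)\le o(1)+Ce^{\gamma t}$ on $[t_j,t_0]$. Since $X$ is smooth, (\ref{poly}) gives a subsequence converging smoothly to an ancient solution. It satisfies $(E_A)$ and $b(t)\le Ce^{\gamma t}$. This proves existence.

Now take two noncollapsed solutions emanating from $(X,\xi,\omega_Y)$, and choose $A$ and $k$ which serve for both. The potentials $\psi_t$ are bounded, so (\ref{mass}) gives $\mu\ge c\,\omega_0^n$ on $e^{t\xi}X$. Thus the states $S^t,S'^{\,t}$ have bounded distortion. By Theorem \ref{track},
\[
a(t):=\|S^t-S'^{\,t}\|\le Ce^{\gamma t}.
\]
The two states lie on the same variety, so Lemma \ref{lin} applies with $d=0$. It gives a constant $C_1$ such that, for each $m\ge2$, we have $a(t+m)\le C_1a(t)$ for all sufficiently negative $t$. Choose $m$ with $C_1<e^{\gamma m}$. Then $a(t)\le C_1^la(t-lm)\to0$ as $l\to\infty$. So the solutions agree for very negative $t$, and hence for all $t$.
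\end{proof}

\section{Exponential convergence in backward time}

In this section $\omega(t)$ is an arbitrary noncollapsed ancient solution.

\subsection{Convergence by sequence}

By (\ref{mono}) and Lemma \ref{per}, $H(t)$ increases to a finite limit $H_-$ as $t\to-\infty$. Embed $M$ by orthonormal bases at times tending to $-\infty$. Along any limit flow the integral in (\ref{mono}) vanishes. By Lemma \ref{spec}, every limit is a soliton state, with $H=H_-$.

Let $\Xi(t)$ be the Hermitian operator on $H^0(-kK_M)$ defined by $\frac d{dt}\|s\|^2=-2\langle\Xi s,s\rangle$. Along a convergent sequence it tends to the soliton field $\xi$. We claim that the spectrum of $\Xi(t)$ converges. For a limit $Y$, let $T$ be the compact torus generated by $J\xi$. Then $\xi$ is the unique critical point of the strictly convex function $\zeta\mapsto\int_Ye^{-\theta_\zeta}\omega^n$ on $J\,{\rm Lie}(T)$, where $\theta_\zeta$ is the Hamiltonian. This function is determined by the weights of $T$ on the coordinate ring of $Y$, for which there are countably many possibilities. So the set of limit spectra is countable. It is also connected, which proves the claim.

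We can therefore fix a diagonal matrix $\xi$, and choose orthonormal bases at the negative integers $j$ in which $\Xi(j)\to\xi$. Denote the states by $S_j$, so that $S_{j+1}=B_jS_j(1)$ for matrices $B_j$. Since all limits are solitons, $B_j=U_je^\xi+o(1)$ with $U_j$ unitary and commuting with $\xi$. Rotating the bases one after another, we arrange that $B_j\to e^\xi$ as $j\to-\infty$.

By the roughness of exponential dichotomies \cite[\S7.6]{Hen}, there are splittings of $\CC^{N+1}$, carried to one another by the $B_j$, which converge to the eigenspace splitting of $\xi$. So after changing the bases by matrices tending to $1$, we may also assume that each $B_j$ commutes with $\xi$. Every limit of the $S_j$ is still a soliton state with vector field $\xi$.

Put $W_j=\lim_{t\to-\infty}e^{t\xi}X_j$. This variety is invariant under $\xi$, and $W_{j+1}=B_jW_j$. The matrices $B_j$ preserve the decomposition of the Hilbert point into weight vectors of $\xi$. They multiply the norm of a vector of weight $a$ by $e^{a+o(1)}$. So the lowest nonzero component dominates as $j\to-\infty$, and
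\begin{equation}\label{dW}
d(X_j,W_j)^\beta\le Ce^{\gamma j}.
\end{equation}
In particular $W_j\in\HH$ for very negative $j$. At this stage the $W_j$ might still degenerate further. We now rule this out.

\subsection{Approximate symmetry}

\begin{lem}\label{sym}
We have $b_j:=\sup_{\tau\in T}\|\tau S_j-S_j\|\le Ce^{\gamma j}$.
\end{lem}

\begin{proof}
We claim that there are $m_0$ and $C$ such that, for each very negative $j$, some $m\in[1,m_0]$ satisfies
\[
b_{j+m}\le\tfrac12b_j+Ce^{\gamma j}.
\]
The $b_j$ are bounded, so the lemma follows by iterating from $-\infty$ and using (\ref{c1}) in between.

Suppose that the claim fails with $m_0=C=i$ at indices $j=j_i\to-\infty$. By (\ref{c1}) and (\ref{dW}), $e^{\gamma j}=o(b_j)$. Pass to a subsequence with $S_j\to Y$, and choose $m$ with $C_0e^{-\lambda m}<\frac14$ for this $Y$. Let $\tau_i\in T$ realize $b_{j+m}$ up to $o(b_j)$, with $\tau_i\to\tau$. For each $l\ge1$, Lemma \ref{lin} for the pairs $(S_j,\tau_i^lS_j)$ gives functions $w_l$ and $f_l$, with $\|f_l\|_{L^2}\le C_0$. Telescoping gives
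\[
w_l=\sum_{a=0}^{l-1}w_1\circ\tau^{-a}
\]
modulo constants. The elements of $\N$ are $T$-invariant, so $f_l=lf_1$. Hence $f_1=0$. The matrices $B_j$ commute with $T$, so Lemma \ref{lin} gives $\limsup b_{j+m}/b_j\le\frac14$. This is a contradiction.
\end{proof}

For $t\in[j,j+1)$ put $S_t=e^{(t-j)\xi}S_j(t-j)$. By (\ref{c1}), the estimates (\ref{dW}) and Lemma \ref{sym} hold for $S_t$ too.

\subsection{The entropy inequality}

Let $\lambda_a$ be the eigenvalues of $\xi$. Let $z_a$ be the basis which defines $S_t$, and let $N_{a\bar b}=\int\langle z_a,z_b\rangle\,d\mu$ be its Gram matrix.

\begin{prop}\label{gram}
If the basis is held fixed, then at time $t$
\[
\dot N_{a\bar b}=-(\lambda_a+\lambda_b)N_{a\bar b}+O(e^{\gamma t}).
\]
\end{prop}

\begin{proof}
Write $S_t=(X,\omega)$, $W=W_j$ and $\epsilon=e^{\gamma t}$. We write $\approx$ for equality up to $O(\epsilon^c)$ with some $c>0$. Let $\eta$ be a small fixed power of $\epsilon$.

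{\it Step 1: an invariant metric on $W$.} On the $T$-invariant set $\{\sigma_W>\eta^2\}$, the nearest point projection $\pi:W\to X$ is within $C\epsilon\eta^{-C}$ of the inclusion in $C^3$, by $(G)$. Let $\bar\psi$ be the $T$-average of $\psi\circ\pi$. By Lemma \ref{sym}, (\ref{poly}) and interpolation, after adjusting a constant,
\[
\|\bar\psi-\psi\circ\pi\|_{C^2}\le C\epsilon^{1/2}\eta^{-C}.
\]
So $\bar\omega=\omega_0+\dd\bar\psi$ and a suitable multiple $\bar\mu$ of $e^{-\bar\psi}\Omega_W$ agree with $\pi^*\omega$ and $\pi^*\mu$ up to factors $1+O(\epsilon^c)$.

Put $\theta_0=\frac2k\sum\lambda_a|z_a|^2/|z|^2$. Then $\theta=\theta_0+\xi\bar\psi$ is the Hamiltonian of $\xi$ for $\bar\omega$. It is bounded on $\{\sigma_W\ge\eta\}$, because $\bar\psi$ is bounded and the potential of $\bar\omega$ is convex along the orbits of $\xi$. The line spanned by $P$ is $\xi$-invariant, so $L_\xi\Omega_W=-(\theta_0+\kappa)\Omega_W$, where the constant $\kappa$ lies in a fixed finite set. On the limit solitons $\kappa=0$, since $\xi$ is the canonical lift there. So $\kappa=0$ for very negative $t$, and $L_\xi\bar\mu=-\theta\bar\mu$.

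Let $\chi$ be a fixed smooth function of $\log(\sigma_W/\eta)$, equal to $0$ for $\sigma_W\le\eta$ and to $1$ for $\sigma_W\ge e\eta$. We have $|\xi\log\sigma_W|\le C$, because the components of $P\otimes Q$ span a $\xi$-invariant space. So Lemma \ref{vol} and the Cauchy-Schwarz inequality give
\[
\int|\xi\chi|\,d\bar\mu\approx0,\qquad\int|\nabla\chi|_{\bar\omega}\,\bar\omega^n\approx0.
\]
Move $\chi\theta$ to $X$ by $\pi$, extend it by zero, and call the resulting bounded function $f$. The Lie derivatives along $\xi$ of $\chi\bar\mu$ and $\chi\langle z_a,z_b\rangle\bar\mu$ have integral zero. This gives
\begin{equation}\label{parts}
\int f\,d\mu\approx0,\qquad(k+1)\int f\langle z_a,z_b\rangle\,d\mu\approx(\lambda_a+\lambda_b)N_{a\bar b}.
\end{equation}

{\it Step 2: the weighted volume.} Put $\omega_r=(1-r)\omega_0+r\bar\omega$ and $\theta_r=(1-r)\theta_0+r\theta$. Then
\[
\frac d{dr}\int\chi e^{-\theta_r}\omega_r^n=\int\chi e^{-\theta_r}(\Delta_r\bar\psi-\xi\bar\psi)\,\omega_r^n=-n\,{\rm Re}\int e^{-\theta_r}\sqrt{-1}\,\partial\chi\wedge\bar\partial\bar\psi\wedge\omega_r^{n-1}.
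\]
Since $\omega_r\le C\bar\omega$ and $|\nabla\bar\psi|_{\bar\omega}\le C$, this is $\approx0$. Hence
\[
Z:=\int_Xe^{-f}\omega^n\approx\int_We^{-\theta_0}\omega_0^n.
\]
The last integral depends only on the weights of $T$ on the coordinate ring of $W$. These agree with the weights for a limit soliton $Y$. So it equals $\int_Ye^{-u-H_-}\omega^n=Ve^{-H_-}$.

{\it Step 3: conclusion.} The relative entropy of $\mu/V$ with respect to $e^{-f}\omega^n/Z$ is
\[
H(t)+\frac1V\int f\,d\mu+\log\frac ZV\approx H(t)-H_-\le0.
\]
By Pinsker's inequality, the two probability measures differ by $O(\epsilon^c)$ in total variation. As $u$ and $f$ are bounded, $u+H-f$ is within $O(\epsilon^c)$ of a constant in $L^1$. This constant is $\approx0$ by (\ref{parts}). Finally, (\ref{evol}) gives $\dot N_{a\bar b}=-(k+1)\int(u+H)\langle z_a,z_b\rangle\,d\mu$, and we conclude by (\ref{parts}).
\end{proof}

\begin{theo}\label{back}
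The solution $\omega(t)$ emanates exponentially fast from a soliton degeneration.
\end{theo}

\begin{proof}
Fix a very negative $j$, and put $X=X_j$ and $S^t=e^{t\xi}(X,\omega(t))$. Let $\tilde N(t)$ be the Gram matrix of $S^t$. The bases of $S^t$ and $S_t$ differ by a matrix $g_t$ which commutes with $\xi$. So Proposition \ref{gram} says that
\[
-Ce^{\gamma t}\tilde N\le\frac{d\tilde N}{dt}\le Ce^{\gamma t}\tilde N.
\]
Hence $\tilde N(t)$ has a positive definite limit as $t\to-\infty$, and $g_t$ stays in a compact subset of $GL(N+1)$. Along some sequence $t_i\to-\infty$, the states $S^{t_i}$ therefore converge to a soliton state $Y$ with vector field $\xi$. Its variety is $\lim e^{t\xi}X$. Theorem \ref{track}, applied from the times $t_i$, gives $\|S^t-Y\|\le Ce^{\gamma t}$.
\end{proof}

\section{Soliton degenerations of the projective plane}

Let $(X,\xi,\omega_Y)$ be a soliton degeneration of $\CC P^2$ with $\xi\ne0$. By Hacking and Prokhorov \cite{HP}, $Y$ has Picard number one and $K_Y^2=9$. Its singularities are cyclic quotients of the form $\{xy=z^e\}/\mathbb Z_e$, of index $e>1$. If $Y$ is toric, then $Y=\PP(a^2,b^2,c^2)$ with $a^2+b^2+c^2=3abc$. Hamiltonians are normalized by the canonical lift to $-K_Y$.

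\begin{lem}\label{sign}
Suppose that $Y_0=\lim_{t\to-\infty}e^{t\zeta}Y_1$ is a $\mathbb Q$-Gorenstein degeneration of surfaces, and that a singular point $p\in Y_0$ of the above type is smoothed in $Y_1$. Then $\theta_\zeta(p)<0$.
\end{lem}

\begin{proof}
Choose a coordinate $z_0$ which is an eigenvector of $\zeta$ and does not vanish at $p$. Its weight is $k\theta_\zeta(p)/2$. On the local index one cover, the nearby fibres are $\{xy=z^e+c\}$ with $c\ne0$, and $z_0^{-1/k}$ is a holomorphic volume form. Its period over a vanishing cycle has modulus comparable to $|c|^{1/e}$. So it is nonzero and tends to $0$ as $t\to-\infty$. By equivariance this period is a constant multiple of $e^{-t\theta_\zeta(p)/2}$.
\end{proof}

A toric Fano orbifold always has a soliton. Its Hamiltonian is the linear function which minimizes the strictly convex function $Z(\theta)=\int e^{-\theta}$, the integral being taken over the anticanonical polytope \cite{ShZ}.

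\begin{lem}\label{toric}
Let $1+r^2+b^2=3rb$ with $1<r\le b$. Let $p_1,p_r,p_b$ be the coordinate points of $\PP(1,r^2,b^2)$. The soliton Hamiltonian satisfies $\theta(p_r)>0$.
\end{lem}

\begin{proof}
The equation implies $b\ge2r$. Let $y_1,y_r,y_b$ be barycentric coordinates on the polytope, and let $E$ denote the mean for the weight $e^{-\theta}$. The weighted barycenter is the origin. So $E\theta=0$, and $(Ey_1,Ey_r,Ey_b)$ is proportional to $(1,r^2,b^2)$. The divergence theorem for the radial field centered at the vertex $p_b$ gives $E(\theta-\theta(p_b))<2$. Thus $\theta(p_b)>-2$.

Suppose $\theta(p_r)\le0$. On each segment $y_1={\rm const}$, the ratio $x=y_r/(y_r+y_b)\in[0,1]$ then has density proportional to $e^{-\kappa x}$ with $\kappa<2$. Its mean exceeds $\frac12-\frac1{e^2-1}>\frac13$. Hence $3r^2>r^2+b^2$, which contradicts $b\ge2r$.
\end{proof}

\begin{prop}\label{114}
We have $Y=\PP(1,1,4)$.
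\end{prop}

\begin{proof}
The Hamiltonian $\theta_\xi$ has mean zero, so its maximum is positive. By Lemma \ref{sign}, the maximum is attained only at smooth points. If $Y$ is toric, one of its weights is therefore $1$. Lemmas \ref{sign} and \ref{toric} leave only $\PP(1,1,4)$ and $\PP^2$, and the latter has $\xi=0$.

Suppose that $Y$ is not toric. Then $\xi$ generates a $\CC^*$-action. We use the description of $\CC^*$-surfaces and their Cox rings in \cite{HS}. The two extremal fixed sets are joined by chains of orbit closures. Call a chain special if it is reducible or has nontrivial isotropy. A non-toric surface has at least three special chains. The Picard number is the number of extremal fixed curves plus the sum, over all chains, of the number of components minus one.

If the maximum were a curve, all chains would be irreducible, and free because $Y$ is smooth along this curve. So the maximum is a smooth point, and at most two orbits adjacent to it have isotropy. It follows that the minimum is a point and that there are exactly three special chains. Two are irreducible, with coprime isotropy orders $1<r<s$. The third has two components, with orders $1$ and $l$. The minimum is smooth or a cyclic quotient, so it too has at most two adjacent orbits with isotropy. Thus $l=1$, and the Cox ring is
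\[
\CC[x,y,z,w]/(x^s+y^r+zw).
\]
The node of the third chain is Gorenstein, hence smooth. Smoothness at this point and at the maximum shows that the class group is $\mathbb Z$, and that $x,y,z,w$ have degrees $r,s,rs-1,1$. Now $K_Y^2=9$ reads $(r+s)^2=9(rs-1)$. So $r+s=3b$ and $rs=b^2+1$ for an integer $b\ge r$, and $1+r^2+b^2=3rb$.

Rescaling $x$ by a vector field $\zeta$ degenerates $Y$ equivariantly, as $t\to-\infty$, to
\[
Y_0=\{y^r+zw=0\}=\PP(1,r^2,b^2).
\]
The point $p_r=[1:0:0:0]$ is smoothed in $Y$, so $\theta_\zeta(p_r)<0$. The field $\xi$ fixes $x,y$ and acts on $z,w$ with opposite weights, so $\theta_\xi(p_r)=0$. Since $Y$ has a soliton, the modified Futaki invariant of this degeneration is nonnegative \cite{BW}. On $Y_0$ we thus have
\[
\int\theta_\zeta e^{-\theta_\xi}\ge0,\qquad\int\theta_\xi e^{-\theta_\xi}=0.
\]
So the differential of $Z$ at $\theta_\xi$ is a nonnegative multiple of the functional $\theta\mapsto\theta(p_r)$. By convexity, the minimizer of $Z$ has $\theta(p_r)\le0$. This contradicts Lemma \ref{toric}.
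\end{proof}

\section{Concluding remarks}

We now complete the proofs of the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
By Theorems \ref{exist} and \ref{back}, it remains to show that a solution determines its soliton degeneration. Suppose that it emanates from two of them, given at the same sufficiently divisible $k$, whose embeddings differ by $p$. Both moving frames have bounded distortion, as in the proof of Theorem \ref{exist}. So $e^{t\xi'}pe^{-t\xi}$ stays in a compact subset of $PGL(N+1)$. Its entries are linear combinations of real exponentials, so it converges as $t\to-\infty$. The limit carries one soliton to the other.
\end{proof}

\begin{proof}[Proof of Corollary \ref{plane}]
If $\xi=0$, the solution is a static Fubini-Study metric. Otherwise $Y=\PP(1,1,4)$ by Proposition \ref{114}. By the symmetry of the polytope, $\theta_\xi=ch$, where $h$ generates the scaling of the cone. Here $h=-\frac12$ at the vertex, and $h=1$ on the curve at infinity $C_\infty$. The density of $h$ is proportional to $h+\frac12$, so its mean is $\frac12$. Therefore $\int he^{-ch}=0$ for a unique $c$, and $c>0$. By Lemma \ref{sign}, this is the sign which occurs when the Veronese surface degenerates to the cone over its hyperplane section. So that degeneration is a soliton degeneration.

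It is the only test configuration that can occur. Indeed, the total space is smooth along the fixed curve $C_\infty$, and the two normal weights have opposite signs. The points of $X$ which tend to $C_\infty$ form a smooth curve $C$ with $C^2=C_\infty^2=4$, that is, a conic. In linearizing coordinates along $C_\infty$, the valuation ${\rm ord}_Y$ restricts to a multiple of ${\rm ord}_C$ on the function field of $X$. This valuation determines the test configuration, and all smooth conics are projectively equivalent.

The solitons on $Y$ with vector field $\xi$ form one orbit of $GL(2,\CC)$, with $U(2)$ acting by isometries. The group ${\rm Aut}(\CC P^2,C)=PGL(2,\CC)$ and the translations in time together act transitively on this orbit. By Theorem \ref{main} we get exactly one further solution. By uniqueness it is invariant under a subgroup $SO(3)$ of ${\rm Aut}(\CC P^2,C)$.
\end{proof}

\begin{rem}
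By \cite{TZhu}, the second solution converges to the Fubini-Study metric as $t\to+\infty$. Its curvature is unbounded as $t\to-\infty$, since the limit is singular.
\end{rem}

Two cases are left open by our argument.

\begin{q}
When $b_2(M)>1$, there are also ancient solutions in the classes $2\pi c_1(M)+e^t\kappa$, with $\kappa\in H^{1,1}(M,\mathbb R)$. Is a noncollapsed one determined by $\kappa$ and a soliton degeneration?
\end{q}

\begin{q}
Can collapsed ancient solutions be described in a similar way by log canonical anticanonical divisors? The King-Rosenau solution should correspond to a pair of points on $\CC P^1$.
\end{q}

\end{document}
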